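\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[]{On the Hecke algebra of Siegel modular forms\\ of degree $2$ and weight $(j,3)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every fixed $k\geq 3$ the Siegel cusp forms of degree $2$ and weight ${\rm Sym}^j\otimes\det^k$, with $j$ varying, have the same $p$-adic Hecke algebra as the cusp forms of all weights together. The level is fixed and prime to $p$. There is no condition on $p$ or on the residual eigenvalues. In particular, every eigenform lies in the Zariski closure of the eigenforms of weight $(j,3)$ and the same level.
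\end{abstract}

\maketitle

\begin{section}{Introduction}
How much of the arithmetic of Siegel modular forms of degree $2$ can be seen in the weights ${\rm Sym}^j\otimes\det^k$ when $k$ is small and fixed? Cl\'ery and van der Geer \cite{C-vdG} conjectured that for $k=2$ one sees very little: no cusp forms on $\Gamma_2={\rm Sp}(4,\ZZ)$, and only Yoshida lifts on the principal congruence subgroup $\Gamma_2[2]$. For $k=1$ Chenevier proved in an appendix to their paper that there are no cusp forms on either group. In this paper we prove that for $k=3$ one already sees everything, in the $p$-adic sense and for every prime $p$ not dividing the level.

To state the result we need some notation. Let $\nu$ be the multiplier of ${\rm GSp}(4)$. Let $K=\prod_\ell K_\ell$ be a compact open subgroup of ${\rm GSp}(4,\mathbb A_f)$ that contains the scalars $\hat\ZZ^\times$ and satisfies $\nu(K)=\hat\ZZ^\times$, and put
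$$
\Gamma=K\cap{\rm Sp}(4,\QQ)\,.
$$
Examples are $\Gamma_2$, $\Gamma_2[2]$, the groups $\Gamma_0(N)$ and the paramodular groups. Choose $N$ such that $K_\ell={\rm GSp}(4,\ZZ_\ell)$ for $\ell\nmid N$, and let $p\nmid N$ be a prime. We write $\cH$ for the spherical Hecke algebra away from $Np$ with coefficients in $\ZZ_p$. It acts on the space $S_{j,k}(\Gamma)$ of cusp forms of weight $(j,k)$, which we take with coefficients in $\QQ_p$, and it preserves a lattice there. We define compact rings
$$
\TT\subset\prod_{j,k}\End S_{j,k}(\Gamma)\qquad\text{and}\qquad \TT_k\subset\prod_{j}\End S_{j,k}(\Gamma)
$$
as the closures of the images of $\cH$. The first product runs over all weights, including those with $k\leq 2$.

\begin{theorem}\label{main}
For every $k\geq 3$ the projection $\TT\to\TT_k$ is an isomorphism.
\end{theorem}

Explicitly, let $F$ be a cuspidal eigenform on $\Gamma$ of any weight and let $n\geq1$. Then there is a $J$ such that each $T\in\cH$ that annihilates $S_{j,3}(\Gamma)$ for all $j\leq J$ has on $F$ an eigenvalue divisible by $p^n$. This applies for instance to Igusa's form $\chi_{10}$, to the Yoshida lifts of weight $(j,2)$ constructed in \cite{C-vdG} if $p$ is odd, and to paramodular forms of weight $2$. The conjecture of \cite{C-vdG} gives $\TT_2=0$ for $\Gamma=\Gamma_2$, so it implies that the bound $k\geq3$ is optimal.

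We prove a quantitative statement. Recall that $\dim S_{j,k}(\Gamma)=O(j^3)$ for fixed $k$.

\begin{theorem}\label{quant}
Let $k\geq3$ and let $t\in\TT$ be non-zero. There are a constant $c>0$ and an even residue class modulo $\max(2,p-1)$ such that
$$
\rk\bigl(t\mid S_{j,k}(\Gamma)\bigr)\geq c\,j^3
$$
for all $j\leq X$ in this class, with $O(\log X)$ exceptions.
\end{theorem}

\begin{corollary}\label{cong}
Let $F$ be a cuspidal eigenform on $\Gamma$ of any weight, with coefficients in $\overline\QQ_p$, and let $k\geq 3$. Then a positive proportion of the members of an eigenbasis of $\oplus_{j\leq X}S_{j,k}(\Gamma)\otimes\overline\QQ_p$ are not lifts and have the same eigenvalues as $F$ modulo the maximal ideal of $\overline\ZZ_p$, as $X\to\infty$.
\end{corollary}

We comment on earlier work. The density theorems that go back to the infinite fern of Gouv\^ea and Mazur \cite{G-M}, such as \cite{H-M-S,H-S}, let all the weights vary. Scholze \cite{Scholze} showed that the Hecke eigenvalues in completed cohomology are $p$-adically interpolated by those of scalar-valued cusp forms. Emerton and Pa\v sk\=unas \cite{E-P} obtained density results in a fixed weight. In both papers the level at $p$ is unbounded. In Theorem \ref{main} there is no level at $p$, and the difference $k-2$ between the first two Hodge--Tate weights is fixed as well. On the side of representation theory, the coefficient systems for $k=3$ are the symmetric powers of the standard representation. A non-zero ideal of the enveloping algebra annihilates all of them. The point is that no non-zero element of the Iwasawa algebra does.

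The proof has three steps. In Section \ref{sym} we show that a non-zero element of the Iwasawa algebra of a small congruence subgroup is nearly injective on most symmetric powers. This rests on a rigidity theorem of Chai \cite{Chai}. The idea of passing to a completed ring of differential operators is due to Ardakov and Wadsley \cite{A-W1,A-W2}, and Fu \cite{Fu} used it to bound multiplicities of Bianchi forms. In Section \ref{dich} we deduce that an element $t$ has either very small or very large rank on cohomology. In Section \ref{ss} we exclude the first possibility. For this we expand modular forms at the superspecial points, following Serre \cite{Serre} and Ghitza \cite{Ghitza}, and multiply by sections that nearly commute with the Hecke operators, as Scholze does in \cite{Scholze}.

Our results stop short of $k=2$. We neither prove nor use the conjecture of \cite{C-vdG}, and we obtain no bound for the number of eigenforms of weight $(j,2)$ that are not lifts.
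\end{section}

\begin{section}{Modular Forms and Cohomology}\label{coh}
Let $\St$ be the standard representation of ${\rm GSp}(4)$ over $\QQ_p$. For $a\geq b\geq0$ let $V_{a,b}\subset \St^{\otimes(a+b)}$ be the irreducible representation of highest weight $(a,b)$. We have
\begin{equation}\label{dimV}
\dim V_{j+b,b}=(j+1)(b+1)(j+b+2)(j+2b+3)/6\geq j^3/6\,.
\end{equation}
Since $-1\in\Gamma$, only even $j$ will occur. We write $S_{j,k}(\Gamma)(i)$ for the space $S_{j,k}(\Gamma)$ on which the operator of the double coset of $g$ has been multiplied by $\nu(g)^i$. With the usual normalization of the Hecke operators there is for $k\geq3$, after extension of scalars, an embedding of $\cH$-modules
\begin{equation}\label{ES}
S_{j,k}(\Gamma)(i)\hookrightarrow H^3(\Gamma,V_{j+k-3,k-3}\otimes\nu^i)\,,
\end{equation}
see \cite[Ch.\ VI]{F-C}. The following consequence of the work of Weissauer says that the holomorphic forms account for most of the eigenvalues on the right. For $\Gamma_2$ and $\Gamma_2[2]$ there are exact descriptions, see \cite{Petersen,Roesner}.

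\begin{proposition}\label{stable}
Fix $k\geq3$. After extension of scalars, $H^3(\Gamma,V_{j+k-3,k-3})$ has an $\cH$-submodule of codimension $O(j^2)$ that is isomorphic to four copies of the subspace of $S_{j,k}(\Gamma)$ spanned by the eigenforms that are neither CAP nor endoscopic. That subspace has codimension $O(j^2)$ in $S_{j,k}(\Gamma)$.
\end{proposition}

\begin{proof}
We may assume $j>0$. By Kostant's theorem the cohomology of the Borel--Serre boundary is built from the cohomology of finitely many fixed arithmetic subgroups of Levi subgroups, with coefficients of dimension $O(j)$. So the inner cohomology has codimension $O(j)$.

In degree $3$ the inner cohomology comes from cuspidal representations $\Pi$ of ${\rm GSp}(4)$ with $\Pi_\infty$ in a discrete series packet $\{\Pi^H,\Pi^W\}$. Each occurrence of $\Pi$ contributes two copies of $\Pi_f^K$. No such $\Pi$ is CAP, since $j>0$. If $\Pi$ is not a weak endoscopic lift, then $\Pi_f\otimes\Pi^H$ and $\Pi_f\otimes\Pi^W$ have the same multiplicity \cite[Section 1]{W1}. These $\Pi$ give the required submodule.

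A weak endoscopic lift has multiplicity at most one and lies in the packet attached to a pair of elliptic newforms of weights $j+2k-2$ and $j+2$ \cite[Theorem 5.2]{W2}. The local packets have at most two members, and one member at unramified places. The representations with a $K_\ell$-fixed vector lie in finitely many Bernstein components, so their Langlands parameters \cite{G-T} have bounded conductor. The levels of the two newforms are therefore bounded in terms of $K$, and there are $O(j^2)$ pairs. Finally, $\dim\Pi_f^K$ is bounded by uniform admissibility.
\end{proof}

We now put
$$
G={\rm GSp}(4,\ZZ_p)\,,\qquad G_1=\ker\bigl(G\to{\rm GSp}(4,\ZZ/q\ZZ)\bigr)\,,
$$
where $q=p$ for odd $p$ and $q=4$ for $p=2$. We consider the Iwasawa algebras
$$
\Lambda_1=\ZZ_p[[G_1]]\ \subset\ \Lambda=\ZZ_p[[G/\{\pm1\}]]\,.
$$
The ring $\Lambda_1$ is a noetherian domain, so it has a skew field of fractions $D$. The ring $\Lambda$ is free of finite rank over $\Lambda_1$ on either side. By a \emph{coefficient module} we mean a continuous finite-dimensional representation of $G/\{\pm1\}$ over $\QQ_p$.

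The trivial module of the arithmetic group $\Gamma$ has a resolution $P_\bullet$ by finitely generated free $\ZZ[\Gamma]$-modules. Then $C^\bullet={\rm Hom}_\Gamma(P_\bullet,\Lambda)$ is a complex of finitely generated free right $\Lambda$-modules, and $C^\bullet\otimes_\Lambda U$ computes $H^*(\Gamma,U)$ for every coefficient module $U$. The double cosets that span $\cH$ are represented by rational matrices that lie in $G$. Restriction, conjugation and transfer are given on cochains by formulas that are natural in the module. Hence each $T\in\cH$ is induced by a $\Lambda$-linear endomorphism of $C^\bullet$ that does not depend on $U$.

Let $t\in\TT$, and choose $T_n\in\cH$ tending to $t$. Since $\Lambda$ is compact and metrizable, we may pass to a subsequence for which the corresponding endomorphisms of $C^2\to C^3\to C^4$ converge. We fix such a sequence and denote the limit again by $t$. Then $T_n$ tends to $t$ on each $H^3(\Gamma,U)$. By (\ref{ES}) the same holds on each $S_{j,k}(\Gamma)(i)$ with $k\geq3$. We write
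$$
r_t(U)=\rk\bigl(t\mid H^3(\Gamma,U)\bigr)\,.
$$
This function is additive on direct sums.
\end{section}

\begin{section}{Measures Acting on Symmetric Powers}\label{sym}
In this section $n\geq2$, and $\mathcal P_d=\Sym^d(\QQ_p^n)$ is the space of forms of degree $d$ in $z_1,\ldots,z_n$. A $\ZZ_p$-valued measure on the set $M$ of $n\times n$ matrices over $\ZZ_p$ acts on $\mathcal P_d$ by integration.

We use the following case of the main theorem of \cite{Chai}: an irreducible reduced closed formal subscheme of a formal torus over $\overline\FF_p$ that is stable under an open subgroup of $\ZZ_p^\times$ is a formal subtorus.

\begin{lemma}\label{faithful}
A non-zero measure $x$ on $M$ acts non-trivially on some $\mathcal P_d$.
\end{lemma}

\begin{proof}
Suppose that $x$ annihilates all $\mathcal P_d$. We may assume that its reduction $\bar x\in\overline\FF_p[[M]]$ is non-zero. Here $M$ is viewed as an additive group, so that $\bar x$ is a function on the formal torus with cocharacter lattice $M^\vee={\rm Hom}(M,\ZZ_p)$.

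Let $\Sigma\subset M^\vee$ be the set of linear forms $g\mapsto\phi(gv)$ with $v\in\ZZ_p^n$ and $\phi\in(\ZZ_p^n)^\vee$. For $\sigma\in\Sigma$ the function $\sigma^d$ is a matrix coefficient of $\mathcal P_d$. So all moments of the measure $\sigma_*x$ on $\ZZ_p$ are zero, and $\sigma_*x=0$. This means that $\bar x$ vanishes on the one-parameter subgroup defined by $\sigma$.

The Zariski closure of the union of these subgroups is thus a proper closed subset of ${\rm Spec}\,\overline\FF_p[[M]]$. It is stable under $\ZZ_p^\times$. Each of its finitely many irreducible components is stable under an open subgroup, and is a proper formal subtorus by Chai's theorem. Hence $\Sigma$ lies in a finite union of hyperplanes of $M^\vee\otimes\QQ_p$. But $\Sigma$ is Zariski dense in the variety of tensors of rank at most one, which is irreducible and lies in no hyperplane. This is a contradiction.
\end{proof}

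\begin{proposition}\label{kernel}
Let $x$ be a non-zero measure supported on the matrices congruent to $1$ modulo $q$. Then
$$
\sum_{d\leq X}\dim\ker(x\mid\mathcal P_d)=O(X^{n-1})\,.
$$
\end{proposition}

\begin{proof}
Let $\mathcal D$ be the $p$-adic completion of the part of degree zero of the Weyl algebra over $\ZZ_p$. Its elements are the sums $\sum a_{\alpha\beta}z^\alpha\partial^\beta$ over multi-indices with $|\alpha|=|\beta|$, where $a_{\alpha\beta}\in\ZZ_p$ tends to $0$. By Taylor's formula a substitution $z\mapsto z+qAz$ acts on polynomials as
$$
\sum_\beta\frac{q^{|\beta|}}{\beta!}\,(Az)^\beta\,\partial^\beta\,.
$$
The numbers $q^{|\beta|}/\beta!$ are $p$-integral and tend to $0$. By integrating we see that $x$ acts on all $\mathcal P_d$ through one element $\xi\in\mathcal D$. By Lemma \ref{faithful} we have $\xi\neq0$. After dividing by a power of $p$ we may assume that its reduction $\bar\xi$ modulo $p$ is non-zero.

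Order the pairs $(\alpha,\beta)$ by total degree and then lexicographically. Let $(\alpha_0,\beta_0)$ be the leading exponent of the finite sum $\bar\xi$. Then $z^\alpha\partial^\beta\bar\xi$ has leading exponent $(\alpha+\alpha_0,\beta+\beta_0)$. Call a monomial $z^\alpha\partial^\beta\in\mathcal D$ \emph{reduced} if some coordinate of $(\alpha-\alpha_0,\beta-\beta_0)$ is negative. Division with remainder shows that $\mathcal D/(p\mathcal D+\mathcal D\xi)$ is spanned by the reduced monomials. By successive approximation, each element of $\mathcal D$ is congruent modulo $\mathcal D\xi$ to a convergent linear combination of reduced monomials.

A monomial with $|\beta|=d$ annihilates $\mathcal P_{d'}$ for $d'<d$, and these monomials form a basis of $\End\mathcal P_d$. So the map $\mathcal D\otimes\QQ_p\to\oplus_{d\leq X}\End\mathcal P_d$ is surjective. The quotient of the target by the left ideal generated by $\xi$ has dimension
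$$
\sum_{d\leq X}\dim\mathcal P_d\cdot\dim\ker(x\mid\mathcal P_d)\,,
$$
and it is spanned by the reduced monomials with $|\beta|\leq X$. There are $O(X^{2n-2})$ of these, because the $2n$ exponents satisfy $|\alpha|=|\beta|$ and one of them is bounded. Since $\dim\mathcal P_d\gg d^{n-1}$, the kernels with $X/2<d\leq X$ have total dimension $O(X^{n-1})$. Summing over dyadic intervals gives the result.
\end{proof}

\begin{corollary}\label{two}
Let $x\in\Lambda_1$ be non-zero and let $b\geq0$ be fixed. Then we have
\begin{itemize}
\item[(1)] $\sum_{d\leq X}\dim\ker\bigl(x\mid\Sym^d(\St\oplus\St)\bigr)=O(X^7)$;
\item[(2)] $\sum_{j\leq X}\dim\ker\bigl(x\mid V_{j+b,b}\bigr)=O(X^3)$.
\end{itemize}
\end{corollary}

\begin{proof}
The first statement is the case $n=8$ of Proposition \ref{kernel}.

For the second, let $L$ be a $G$-stable lattice in $V_{b,b}$. With the diagonal left action of $G_1$ the module $L\otimes\Lambda_1$ is free over $\Lambda_1$, as one sees from the map $w\otimes g\mapsto gw\otimes g$. So $x$ acts injectively on it. This action commutes with right multiplication by $\Lambda_1$. It is therefore given by a square matrix $\Delta$ over $\Lambda_1$ that is invertible over $D$. By clearing denominators we find a matrix $B$ over $\Lambda_1$ and a non-zero $x'\in\Lambda_1$ with $B\Delta=x'\cdot{\rm id}$.

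Now $x$ acts through $\Delta$ on
$$
V_{b,b}\otimes\Sym^j(\St)=(L\otimes\Lambda_1)\otimes_{\Lambda_1}\Sym^j(\St)\,.
$$
Its kernel there has dimension at most $\dim V_{b,b}\cdot\dim\ker(x'\mid\Sym^j(\St))$. This tensor product contains $V_{j+b,b}$, and we apply Proposition \ref{kernel} to $x'$ with $n=4$.
\end{proof}
\end{section}

\begin{section}{The Rank of an Operator on Cohomology}\label{dich}
Let $\mu\subset\ZZ_p^\times$ be the group of roots of unity, viewed as scalars in $G$. The characters of $\mu/\{\pm1\}$ correspond to the even residue classes modulo $\max(2,p-1)$. They define central idempotents $\varepsilon\in\Lambda$ with sum $1$. Such an idempotent acts as the identity on $V_{a,b}$ if $a+b$ lies in the corresponding class.

\begin{lemma}\label{ideal}
A non-zero two-sided ideal of $\Lambda$ contains an element $x\varepsilon$, where $x\in\Lambda_1$ is non-zero and $\varepsilon$ is one of these idempotents.
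\end{lemma}

\begin{proof}
If $H$ is a compact $p$-adic analytic group without non-trivial finite normal subgroups, then $\FF_p[[H]]$ is a prime ring \cite[Theorem A]{A-B}, and hence so is $\ZZ_p[[H]]$. This applies to $H=G/\mu$. Indeed, a finite normal subgroup centralizes an open subgroup, so it lies in $\ZZ_p^\times/\mu$, which is torsion-free. Thus $\Lambda\varepsilon$ is prime for the trivial character. For odd $p$ the other factors $\Lambda\varepsilon$ are isomorphic to this one, by twisting with powers of the Teichm\"uller character of $\nu$.

The given ideal meets some factor $\Lambda\varepsilon$ non-trivially. By Goldie's theorem it contains a non-zero-divisor $y$ of this prime noetherian ring. The left $\Lambda_1$-modules $\Lambda\varepsilon$ and $\Lambda y$ have the same finite rank, so their quotient is torsion. Hence $x\varepsilon\in\Lambda y$ for some non-zero $x\in\Lambda_1$.
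\end{proof}

\begin{proposition}\label{alternative}
Let $t$ be as in Section \ref{coh}. There are a non-zero $x\in\Lambda_1$ and a constant $c>0$ such that one of the following holds.
\begin{itemize}
\item[(1)] For all coefficient modules $U$ we have $r_t(U)\leq c\,\dim\ker(x\mid U)$.
\item[(2)] For one of the idempotents $\varepsilon$ and all coefficient modules with $\varepsilon U=U$ we have $r_t(U)\geq c\,\rk(x\mid U)$.
\end{itemize}
\end{proposition}

\begin{proof}
We regard $C^\bullet$ as a complex of free right $\Lambda_1$-modules, choose bases, and write $\delta$ for the differentials. Let $m$ be the rank of $C^3$.

Suppose first that $t$ is zero on $H^3(C^\bullet\otimes_{\Lambda_1}D)$. By linear algebra over $D$ we have $t=\delta A+B\delta$ in degree $3$, with matrices $A$ and $B$ over $D$. Write $A=A'x_1^{-1}$ and $B=x_2^{-1}B'$, with $A',B'$ over $\Lambda_1$ and $x_1,x_2\in\Lambda_1$ non-zero. Then
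$$
x_2\,t\,x_1=x_2\,\delta A'+B'\delta\,x_1\,.
$$
So if a cocycle $z\in C^3\otimes_{\Lambda_1}U=U^m$ has the form $x_1z'$, then $tz-\delta A'z'$ is annihilated by $x_2$. The rank of $t$ on $H^3(C^\bullet\otimes_{\Lambda_1}U)$ is therefore at most
$$
m\dim{\rm coker}(x_1\mid U)+m\dim\ker(x_2\mid U)\leq 2m\dim\ker(x_1x_2\mid U)\,.
$$
Since $U$ is a direct summand of $\Lambda\otimes_{\Lambda_1}U$, this bounds $r_t(U)$ as well. So (1) holds.

Suppose next that $t$ is not zero on $H^3(C^\bullet\otimes_{\Lambda_1}D)$. After clearing denominators we find a cocycle $z\in C^3$ and a $\Lambda_1$-linear form $\phi:C^3\to\Lambda_1$ that vanishes on coboundaries, with $\phi(tz)\neq0$. Put
$$
\Phi(w)=\sum_g\phi(wg^{-1})\,g\,,
$$
where $g$ runs over representatives of the cosets $G_1g$ in $G/\{\pm1\}$. Then $\Phi:C^3\to\Lambda$ is $\Lambda$-linear and vanishes on coboundaries, and $y=\Phi(tz)$ is non-zero. For each $U$ the composite
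$$
U\xrightarrow{\ z\ }H^3(\Gamma,U)\xrightarrow{\ t\ }H^3(\Gamma,U)\xrightarrow{\ \Phi\ }U
$$
is the action of $y$, so that $r_t(U)\geq\rk(y\mid U)$. By Lemma \ref{ideal} we can write $x\varepsilon=\sum_{i=1}^r a_i\,y\,b_i$ with $a_i,b_i\in\Lambda$ and $x\in\Lambda_1$ non-zero. This gives (2) with $c=1/r$.
\end{proof}
\end{section}

\begin{section}{Expansion at the Superspecial Points}\label{ss}
Starting from one cusp form that is not annihilated by $t$, we construct many.

\begin{proposition}\label{many}
Suppose that $t$ is non-zero on $S_{j_0,k_0}(\Gamma)$. There are positive integers $e$ and $A$, with $e$ even, such that
$$
\rk\bigl(t\mid S_{j_0+em,\,k_0+em'}(\Gamma)(ei)\bigr)\geq m^4/6
$$
for all integers $m\geq1$, $m'\geq Am$ and $i\geq0$.
\end{proposition}

We first fix the geometric setting. Let $\cO$ be the ring of Witt vectors of $\overline\FF_p$. Choose a neat open normal subgroup $K'\subset K$ that has the same component at $p$. Let $\mathcal X$ be the Siegel threefold of level $K'$ over $\cO$, with Hodge bundle $\EE$. It is smooth, and $\det\EE$ extends to an ample line bundle on its minimal compactification \cite{F-C,Lan}. Summation over $K/K'$ gives a map $\Tr$ from cusp forms of level $K'$ to cusp forms on $\Gamma$.

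The superspecial points of the special fibre form a non-empty finite set. Let $\mathcal I\subset\cO_{\mathcal X}$ be its ideal sheaf, which contains $p$.

\begin{lemma}\label{lift}
There is an integer $a\geq 3$ such that for $r\geq1$ and $l\geq a(j+r)$ every section of $\Sym^j(\EE)\otimes(\det\EE)^l\otimes\cO_{\mathcal X}/\mathcal I^r$ is the image of a cusp form of level $K'$ over $\cO$.
\end{lemma}

\begin{proof}
We apply Serre's vanishing theorem on the minimal compactification, to the ideal of the boundary and to a coherent extension of $\EE$. This gives an $a$ with the following properties for all $l\geq a$. The scalar-valued cusp forms of weight $l$ map onto the sections of $(\det\EE)^l$ modulo $\mathcal I^2$. The forms of weight $(1,l)$ map onto the sections of $\EE\otimes(\det\EE)^l$ modulo $\mathcal I$.

Let $r'<r$. We multiply $r'$ scalar-valued forms of weight $a$ that lie in $\mathcal I$ with $j$ forms of weight $(1,a)$ and with one scalar-valued cusp form of weight $l-a(j+r')\geq a$. Such products are cusp forms, and they span $\Sym^j(\EE)\otimes(\det\EE)^l\otimes\mathcal I^{r'}/\mathcal I^{r'+1}$. The lemma follows by induction on $r'$.
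\end{proof}

For a superspecial point $s$ let $R_s$ be the ring of formal sections at $s$ of all weights. Thus
$$
R_s=\cO[[z_1,z_2,z_3]][x_1,x_2,x_3]\,,
$$
where the $z_i$ are local coordinates, $x_1,x_2$ is a basis of $\EE$, and $x_3$ is a basis of $\det\EE$. Let $v_s$ be the monomial valuation with
$$
v_s(p)=2\,,\qquad v_s(z_i)=1\,,\qquad v_s(x_i)=0\,.
$$
The elements of valuation at least $r$ form the ideal $\sum_{2a+b\geq r}p^a\mathcal I^bR_s$, so $v_s$ does not depend on the choices. The associated graded ring is the polynomial ring
$$
\overline\FF_p[\varpi]\otimes\Sym(\Omega_s\oplus\EE_s\oplus\det\EE_s)\,.
$$
Here $\varpi$ is the symbol of $p$, and $\Omega_s$ is the cotangent space of the special fibre. For $f=(f_s)\in\prod_sR_s[1/p]$ we put $v(f)=\min_sv_s(f_s)$. A non-zero form on $\Gamma$ has finite valuation, since the Siegel threefold of level $K$ is connected.

An isogeny $\phi$ of degree prime to $p$ between superspecial points $s$ and $s'$, compatible with the polarizations up to a scalar, identifies their deformation spaces and Hodge bundles. So it defines an isomorphism $\phi^*:R_{s'}\to R_s$ that respects weights and valuations. For $T\in\cH$ and a form $f$ of level $K'$, weight $(j,l)$ and twist $i$, the definition of the Hecke operators gives a finite sum
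\begin{equation}\label{hecke}
(T\Tr f)_s=\sum_\phi c_\phi(j,l,i)\,\phi^*f_{s'}\,.
\end{equation}
The isogenies that occur do not depend on $(j,l,i)$. Each coefficient $c_\phi(j,l,i)$ is an element of $\ZZ_p$ times a normalizing power of a multiplier prime to $p$. Its class modulo $p^M$ therefore depends only on $(j,l,i)$ modulo $(p-1)p^M$.

\begin{lemma}\label{invariants}
Let $M\geq1$. There are an even multiple $e$ of $(p-1)p^M$ and elements $u_1,u_2,u_3,w_1,w_2,h$ of $\prod_sR_s$ with the following properties.
\begin{itemize}
\item[(1)] The $u_i$ have weight $(0,0)$ and valuation $e$ at each $s$. The $w_i$ have weight $(e,0)$ and $h$ has weight $(0,e)$, and these have valuation $0$ at each $s$.
\item[(2)] At each $s$ the six symbols are algebraically independent over $\overline\FF_p[\varpi]$.
\item[(3)] For each monomial $Q$ in these six elements and each $\phi$ as above we have $v_s(\phi^*Q_{s'}-Q_s)\geq v(Q)+M$.
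\end{itemize}
\end{lemma}

\begin{proof}
A superspecial abelian surface has a canonical model over $\FF_{p^2}$ on which Frobenius is $-p$, and all homomorphisms between such models are defined over $\FF_{p^2}$, see \cite{Ghitza}. Hence $\EE_s$ and $\det\EE_s$ have $\FF_{p^2}$-structures that are respected by all $\phi^*$. The same holds for $\Omega_s$, because the Kodaira--Spencer isomorphism $\Omega_s\cong\Sym^2(\EE_s)$ is compatible with $\phi^*$ up to a factor in $\FF_p^\times$.

The finite group ${\rm GL}(r,\FF_{p^2})$ has $r$ algebraically independent homogeneous invariants on the symmetric algebra of its standard representation. We choose such invariants for $r=3,2,1$. After taking powers we may assume that they all have the same degree $e_0$, and that $2(p-1)$ divides $e_0$. They define six canonical elements in the graded ring of each $R_s$, and these correspond under all $\phi^*$. Lift them to elements of $R_s$ of the same weights. The lifts satisfy (1) and (2) with $e_0$ in place of $e$, and (3) with $1$ in place of $M$.

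If $v_s(f-g)\geq v_s(f)+r$ with $r\geq1$, then the binomial theorem gives $v_s(f^p-g^p)\geq v_s(f^p)+r+1$. So the $p^M$th powers of the lifts have all the required properties, with $e=e_0p^M$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{many}]
Choose an integral form $F\in S_{j_0,k_0}(\Gamma)$ with $tF\neq0$, and put $n_0=[K:K']$. Apply Lemma \ref{invariants} with an $M>v(n_0\,tF)$. Given $m$ and $m'$, we consider the monomials
$$
Q=u_1^{\alpha_1}u_2^{\alpha_2}u_3^{\alpha_3}\,w_1^{\beta}w_2^{m-\beta}\,h^{m'}\,,\qquad \alpha_1+\alpha_2+\alpha_3\leq m\,,\quad 0\leq\beta\leq m\,.
$$
There are more than $m^4/6$ of them. Each has $v(Q)\leq em$, and $QF$ is a formal section of weight $(j,l)=(j_0+em,k_0+em')$.

There is an $A$ such that $m\geq1$ and $m'\geq Am$ imply $l\geq a(j+em+M)$. By Lemma \ref{lift} there is then a cusp form $f_Q$ of level $K'$ and weight $(j,l)$ with
$$
v(f_Q-QF)\geq em+M\geq v(Q)+M\,.
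$$
We view $F_Q=\Tr f_Q$ as an element of $S_{j,l}(\Gamma)(ei)\otimes\cO[1/p]$.

Let $T\in\cH$ and compute $TF_Q$ by (\ref{hecke}). We replace $f_Q$ by $QF$, then $\phi^*Q_{s'}$ by $Q_s$, and then $c_\phi(j,l,ei)$ by $c_\phi(j_0,k_0,0)$. Each replacement changes the sum by terms of valuation at least $v(Q)+M$. The result is $Q\cdot T\Tr F=n_0\,Q\cdot TF$. Taking $T=T_n$ and passing to the limit, we obtain
\begin{equation}\label{commute}
v(tF_Q-n_0\,Q\cdot tF)\geq v(Q)+M\,.
\end{equation}

Now let $P=\sum\lambda_QQ$ be a non-trivial linear combination with coefficients in $\cO[1/p]$. By part (2) of Lemma \ref{invariants} we have $v_s(P)=\min_Qv(\lambda_QQ)$ at each $s$. Hence
$$
v(n_0\,P\cdot tF)=v(P)+v(n_0\,tF)<v(P)+M\,.
$$
By (\ref{commute}) the form $\sum\lambda_Q\,tF_Q$ differs from $n_0\,P\cdot tF$ by terms of valuation at least $v(P)+M$, so it is non-zero. Thus the forms $tF_Q$ are linearly independent.
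\end{proof}
\end{section}

\begin{section}{Modular Forms of Weight $(j,k)$ for Fixed $k$}
\begin{proof}[Proof of Theorem \ref{quant}]
Let $t\in\TT$ be non-zero. It is non-zero on some $S_{j_0,k_0}(\Gamma)$, with $j_0$ even. We extend it to cohomology as in Section \ref{coh}.

We first exclude case (1) of Proposition \ref{alternative}. In that case part (1) of Corollary \ref{two} would give
\begin{equation}\label{small}
\sum_{d\leq X,\ d\ \mathrm{even}}r_t\bigl(\Sym^d(\St\oplus\St)\bigr)=O(X^7)\,.
\end{equation}
By Cauchy's formula $\Sym^{a+b}(\St\otimes\QQ_p^2)$ contains $a-b+1$ copies of the Schur functor of $\St$ of type $(a,b)$, and this Schur functor contains $V_{a,b}$. In degree $2$ we find a copy of $\nu\subset\wedge^2\St$. Multiplying by its powers shows that $V_{a,b}\otimes\nu^i$ occurs at least $a-b+1$ times in $\Sym^{a+b+2i}(\St\oplus\St)$.

Take $e$ and $A$ from Proposition \ref{many}, and let $(m,m',i)$ run over the triples with
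$$
Y\leq m\leq2Y\,,\qquad 2AY\leq m'\leq3AY\,,\qquad 0\leq i\leq Y\,.
$$
By (\ref{ES}) these give $\gg Y^3$ distinct representations $V_{a,b}\otimes\nu^{ei}$, with $a-b=j_0+em$ and $b=k_0+em'-3$. Each has $r_t\gg Y^4$, and each occurs at least $Y$ times as a direct summand of a symmetric power of even degree $O(Y)$. Together they contribute $\gg Y^8$. This contradicts (\ref{small}).

So case (2) holds, for some $x$, $\varepsilon$ and $c$. Put $b=k-3$, and consider the residue class of those $j$ for which $\varepsilon$ is the identity on $V_{j+b,b}$. By part (2) of Corollary \ref{two}, an interval $X/2<j\leq X$ contains only a bounded number of $j$ with $\dim\ker(x\mid V_{j+b,b})>j^3/12$. So there are $O(\log X)$ such $j\leq X$. For all other $j$ in our class, (\ref{dimV}) gives
$$
r_t(V_{j+b,b})\geq c\,j^3/12\,.
$$
On the other hand Proposition \ref{stable} gives
$$
r_t(V_{j+b,b})\leq4\,\rk\bigl(t\mid S_{j,k}(\Gamma)\bigr)+O(j^2)\,.
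$$
The theorem follows by comparing the two inequalities.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The projection $\TT\to\TT_k$ has dense image and $\TT$ is compact, so it is surjective. It is injective by Theorem \ref{quant}. By compactness its inverse is continuous. This gives the explicit form of the theorem stated in the Introduction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cong}]
The commutative profinite ring $\TT$ is a product of local rings. Let $t$ be the idempotent of the factor to which $F$ belongs, and let $f$ be the degree of its residue field over $\FF_p$. The eigenvalues of an eigenform in the image of $t$ reduce to one of the $f$ Galois conjugates of the residual eigenvalues of $F$. The group ${\rm Gal}(\overline\QQ_p/\QQ_p)$ permutes these conjugates transitively, so each of them accounts for a proportion $1/f$ of the image of $t$. By Theorem \ref{quant} this gives $\gg X^4$ eigenforms with $j\leq X$, out of $O(X^4)$. By Proposition \ref{stable} only $O(X^3)$ of them are CAP or endoscopic, which is what we mean by lifts.
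\end{proof}
\end{section}

\end{document}
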